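# Global attraction for the three-dimensional Vlasov–Poisson system with an emitting wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the repulsive Vlasov–Poisson system under gravity in $\mathbb T^2\times(0,\infty)$, with prescribed inflow at a grounded wall. C. Kim constructed small inhomogeneous steady states and proved that they attract small solutions. We prove that small steady states attract all solutions. Every initial datum with a Gaussian upper bound, of any size and without symmetry or regularity, generates a unique global solution, which converges exponentially to the steady state. The proof uses a strict Lyapunov functional for these non-equilibrium states and a Pfaffelmoser-type estimate that is uniform in time. We also prove that monotone steady states of arbitrary amplitude are exponentially stable. For Maxwellian inflow and planar data we remove all smallness assumptions.

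## 1. Introduction

Let $\Omega=\mathbb T^2\times(0,\infty)$ with $\mathbb T=\mathbb R/\mathbb Z$. Write $x=(x',x_3)$ and $\gamma_\mp=\{x_3=0,\ \pm v_3>0\}$, and fix $g>0$. We consider

$$
\begin{gathered}
\partial_tF+v\cdot\nabla_xF-(\nabla\phi+ge_3)\cdot\nabla_vF=0,\qquad F|_{\gamma_-}=G(x',v),\qquad F|_{t=0}=F_0,\\
-\Delta\phi=\int F\,dv,\qquad \phi|_{x_3=0}=0,\qquad \nabla\phi\to0\ \text{ as }x_3\to\infty .
\end{gathered}\tag{1}
$$

Set
$$w=(|v|^2+2gx_3)^{1/2},\qquad \mathcal G(A,\beta)=\{F\text{ measurable}:\ 0\le F\le Ae^{-\beta w^2}\}.$$
A *solution* is constant along characteristics, takes the data $F_0$ and $G$, and lies in some $\mathcal G(A,\beta)$ on each compact time interval.

A *regular steady state* is a time-independent solution $(h,\Phi)$ such that $h$ is locally Lipschitz on $\overline\Omega\times\mathbb R^3$ away from $\{x_3=v_3=0\}$ and
$$h+|\nabla_vh|\le A_he^{-\beta_hw^2},\qquad g_*:=g+\inf\partial_3\Phi>0 .$$

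### Previous results

Kim [9] proved the following. If $\beta>\tilde\beta>\max(1,4/g)$ and
$$\epsilon_G=\|e^{\beta|v|^2}G\|_\infty+\|e^{\tilde\beta|v|^2}\nabla_{x',v}G\|_\infty$$
is small, there is a regular steady state with $A_h\le C\epsilon_G$ and $|\nabla\Phi|\le g/2$. He proved exponential convergence to it, for both signs of the interaction, when $F_0$ is compatible with $G$ and small in a weighted $W^{1,\infty}$ norm. His hypotheses force $|\nabla\phi|\le g/2$ at all times, so that gravity returns each particle to the wall.

Jin–Kim [8] and Jang–Kim [7] extended this perturbative theory to relativistic two-species plasmas and to Vlasov–Maxwell. Suzuki–Takayama–Zhang [14] and Badsi [1] proved local stability of sheaths in one space dimension.

For large data, Ben Abdallah and Dolbeault [3] found a relative entropy in bounded domains when the inflow is a decreasing function of the energy. In the collisionless case they identified the long-time limit only in one dimension, under strong regularity assumptions. I know of no previous result in which a nonzero steady state of the three-dimensional collisionless system attracts all large solutions.

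### New results

Let $K$ be the Green function of the Poisson problem in (1), and let $k=\nabla_xK$. For a regular steady state define
$$E=\tfrac12|v|^2+gx_3+\Phi,\qquad a=1+E+v_3,$$
$$\kappa=\sup_{y\in\Omega}\iint\big(2h\,|v+e_3|+a\,|\nabla_vh|\big)\,|k(x,y)|\,dx\,dv .$$

**Theorem 1 (arbitrary initial data).** *Let $h$ be a regular steady state with $\kappa<g_*$. There is $\lambda>0$, depending only on $g$ and $h$, with the following property. For all $A,\beta>0$ there are $C,\beta'>0$ such that every $F_0\in\mathcal G(A,\beta)$ generates a unique global solution of (1), and*
$$\|e^{\beta'w^2}(F(t)-h)\|_{L^\infty}+\|\nabla\phi(t)-\nabla\Phi\|_{L^\infty}\le Ce^{-\lambda t}\qquad(t\ge0).\tag{2}$$

Kim's steady states have $\kappa\le C\epsilon_G$, so Theorem 1 applies to every inflow with $\epsilon_G$ small. The inflow need not be isotropic, monotone or independent of $x'$. **The condition on the inflow does not depend on $F_0$.** In particular the self-consistent field may exceed gravity by any factor. It also follows that (1) has no other steady or time-periodic solution with a Gaussian bound.

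Next we remove the smallness of the steady state. Let
$$G=\mu(|v|^2/2),\qquad \mu\in C^1[0,\infty),\qquad \mu'<0<\mu,\qquad \mu(s)+|\mu'(s)|\le Ce^{-cs}.\tag{3}$$
Define $U(x_3)$ by $U(0)=0$ and
$$U'=\Big(g^2+2\int_U^\infty\!\!\int\mu(\tfrac12|v|^2+s)\,dv\,ds\Big)^{1/2}.$$
Differentiating shows that $h=\mu(\frac12|v|^2+U)$, $\Phi=U-gx_3$ is a regular steady state with $g_*=g$.

**Theorem 2 (arbitrary amplitude).** *Let $g>0$ be arbitrary and assume (3). There is $\lambda>0$ such that for all $A,\beta>0$ there are $\delta,C,\beta'>0$ with the following property. If $F_0\in\mathcal G(A,\beta)$ and $\|F_0-h\|_{L^1}\le\delta$, the solution is global, satisfies (2), and*
$$\|F(t)-h\|_{L^1}\le C\|F_0-h\|_{L^1}^{1/3}e^{-\lambda t}.$$

**Theorem 3 (no smallness, planar data).** *If $\mu(s)=ne^{-s/\theta}$ with arbitrary $n,\theta,g>0$, the conclusion of Theorem 1 holds for all $F_0\in\mathcal G(A,\beta)$ that are independent of $x'$.*

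The repulsive sign is necessary in Theorem 1 (Section 9). I do not settle the case in which the inflow and a non-planar perturbation are both large.

**Notation.** We write
$$f=F-h,\qquad \psi=\phi-\Phi,\qquad \varrho=\int f\,dv,\qquad M(t)=\|f(t)\|_{L^1}.$$
Unmarked integrals are over $\Omega\times\mathbb R^3$, or over $\Omega$ for functions of $x$. The distance in $\mathbb T^2\times\mathbb R$ is $|x-y|$. Constants in a priori estimates may depend on $g,h,A,\beta$, but not on time.

## 2. Preliminaries

### The field

We have $K(x,y)=\Gamma(x-y)-\Gamma(x-y^*)\ge0$, where $y^*=(y',-y_3)$ and
$$\Gamma(x)=-\frac{|x_3|}2+\sum_{\xi\in2\pi\mathbb Z^2\setminus0}\frac{e^{i\xi\cdot x'-|\xi||x_3|}}{2|\xi|}.$$
The function $\Gamma-(4\pi|x|)^{-1}$ is harmonic near $0$, and $|x-y^*|\ge|x-y|$. Hence
$$|k|\lesssim1+|x-y|^{-2},\qquad|\nabla_{x,y}k|\lesssim|x-y|^{-3},\qquad |k|\lesssim e^{-(x_3-y_3)}\ \text{ if }x_3\ge y_3+1.\tag{4}$$
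Since $k(x,y)=0$ for $y_3=0$, we extend $k$ by zero to $y_3<0$. Put $\omega(r)=r\log(e+1/r)$.

**Lemma 4.**

(a) $\int(1+|x-y|^{-2})|\rho(y)|\,dy\lesssim\|\rho\|_1+\|\rho\|_1^{1/3}\|\rho\|_\infty^{2/3}$.

(b) *The field $\nabla K\rho$ has modulus of continuity $C\|\rho\|_{L^1\cap L^\infty}\,\omega$.*

(c) *Let $X,\tilde X$ map a space with positive measure $m$ into $\mathbb T^2\times\mathbb R$, with $|X-\tilde X|\le d$. Suppose both image measures have densities in $\Omega$ of $L^1\cap L^\infty$ norm at most $R$. Then*
$$\sup_{x\in\Omega}\int|k(x,X)-k(x,\tilde X)|\,dm\lesssim R\,\omega(d).$$

*Proof.* For (a), split the integral at $|x-y|^3=\|\rho\|_1/\|\rho\|_\infty$.

In (c) we may assume $d\le1/4$, by (a). Where $|x-X|\le2d$, estimate the two terms separately to get $CRd$. Elsewhere the integrand is at most
$$Cd\big(|x-X|^{-3}1_{X\in\Omega}+|x-\tilde X|^{-3}1_{\tilde X\in\Omega}\big),$$
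and both distances are at least $d$. This integrates to $CR\omega(d)$. The proof of (b) is the same. ∎

### Characteristics

Extend the field to $x_3<0$ by its value at $(x',0)$. Since $\phi\ge0$ vanishes on the wall, this value is a nonnegative multiple of $e_3$. The field is log-Lipschitz, so the characteristics $Z=(X,\dot X)$, given by $\ddot X=-\nabla\phi(t,X)-ge_3$, form a measure-preserving flow. Near and below the wall, $\ddot X_3\le-g/2$. Thus a characteristic lies in $\Omega$ during at most one time interval, and it enters and leaves transversally.

Label the characteristics that meet $\Omega$ during $[s,t]$ by their starting points $\zeta$. These lie in $\{s\}\times\Omega\times\mathbb R^3$, with measure $d\zeta=dx\,dv$, or in $(s,t)\times\gamma_-$, with measure $d\zeta=v_3\,d\tau\,dx'\,dv$. By Liouville's theorem the flow carries $d\zeta$ to Lebesgue measure.

Let $D$ be the derivative along characteristics. Integration along them gives
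$$\int u(t)+\int_s^t\!\!\int_{\gamma_+}u|v_3|=\int u(s)+\int_s^t\!\!\int_{\gamma_-}u|v_3|+\int_s^t\!\!\int Du\tag{5}$$
whenever $u$ is absolutely continuous on almost every characteristic and $u,Du$ have Gaussian bounds. Along almost every characteristic,
$$Df=\nabla\psi\cdot\nabla_vh,\qquad f|_{\gamma_-}=0,\qquad DE=-v\cdot\nabla\psi,\qquad |Dw|\le|\nabla\phi|.\tag{6}$$

**Lemma 5.** *If $F_0,G\in\mathcal G(A,\beta)$, a solution exists for a time depending only on $g,A,\beta$. Solutions are unique, and $t\mapsto\nabla\phi(t)$ is continuous in $L^\infty$.*

*Proof.* We use the Lagrangian iteration familiar from Yudovich's theorem [10]. Starting from $\phi^0=0$, transport the data by the flow $Z^n$ of $\nabla\phi^n$, and let $\phi^{n+1}$ be the resulting potential. Thus
$$\nabla\phi^{n+1}(t,x)=\int k(x,X^n(t,\zeta))\,dm(\zeta).$$
Here $m$ is $d\zeta$ weighted by $F_0$ and $G$, and a particle is kept at its entry point until it enters.

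If $|\nabla\phi^n|\le b$ on $[0,1/b]$, the transported density is at most $Ae^{-\beta(w-1)_+^2}$ by (6). Lemma 4(a) then gives $|\nabla\phi^{n+1}|\le b$ for a suitable $b=b(g,A,\beta)$.

By Lemma 4(b) and (c), the bounded functions $d_{n,l}(t)=\sup_\zeta|Z^n-Z^l|(t)$ satisfy
$$d_{n+1,l+1}(t)\lesssim\int_0^t\big[\omega(d_{n+1,l+1})+\omega(d_{n,l})\big].$$
So $d=\limsup_{n,l\to\infty}d_{n,l}$ satisfies $d\lesssim\int_0^t\omega(d)$, and $d=0$ by Osgood's lemma. The flows and fields therefore converge uniformly, and the limit is a solution by Lemma 4(c). The same inequality for two solutions gives uniqueness.

For continuity in time, apply Lemma 4(c) to the particles that start with $w\le R$ and Lemma 4(a) to the others, and let $R\to\infty$. ∎

The next lemma is Kim's flight-time estimate [9], with the pointwise bound on the force replaced by a bound on its time integral.

**Lemma 6.** *Let $\Lambda\ge0$. Suppose a characteristic lies in $\Omega$ during $(s,t)$ and $\int_J|\nabla\psi(\tau,X(\tau))|\,d\tau\le\Lambda+g_*|J|/2$ for all intervals $J\subset(s,t)$. Then, with $C_0=C_0(g,h)\ge1$,*
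$$t-s+w(t)\le C_0(w(s)+\Lambda),\qquad t-s+w(s)\le C_0(w(t)+\Lambda).$$

*Proof.* We have $\dot X_3(\tau)\le\dot X_3(s)+\Lambda-g_*(\tau-s)/2$. Hence
$$0\le X_3(t)\le\frac{w(s)^2}{2g}+(w(s)+\Lambda)(t-s)-\frac{g_*}4(t-s)^2,$$
so $t-s\lesssim w(s)+\Lambda$. By (6), $w(t)\le w(s)+\Lambda+C(t-s)$. Reversing time gives the second inequality. ∎

## 3. A strict Lyapunov functional

Since $\Phi\ge0$, we have $a\ge(1+|v|^2)/6$. Define
$$\mathcal H=\int(1+E+v_3)\,|F-h|+\frac12\int|\nabla\psi|^2 .$$

**Proposition 7.** *For every regular steady state and every solution,*
$$\mathcal H(t)+(g_*-\kappa)\int_s^tM\le\mathcal H(s)\qquad(s\le t).$$

*Proof.* We need two facts about the self-interaction of $f$:
$$\int f\,v\cdot\nabla\psi=\frac d{dt}\,\frac12\int|\nabla\psi|^2,\qquad \int f\,\partial_3\psi=\frac12\int_{x_3=0}(\partial_3\psi)^2\ge0.\tag{7}$$
For the first, fix $s,t$ and apply (5) to $(\psi(s)+\psi(t))f$. The boundary terms vanish and $\int\nabla_vh\,dv=0$, so
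$$\|\nabla\psi(t)\|_2^2-\|\nabla\psi(s)\|_2^2=\int_s^t\!\!\int f(\tau)\,v\cdot\nabla(\psi(s)+\psi(t))\,d\tau .$$
Thus $\|\nabla\psi\|_2^2$ is locally Lipschitz, and continuity of $\nabla\psi$ gives its derivative almost everywhere. For the second fact, integrate
$$\varrho\,\partial_3\psi=-\operatorname{div}(\partial_3\psi\nabla\psi)+\tfrac12\partial_3|\nabla\psi|^2$$
and use $\nabla_{x'}\psi=0$ on the wall.

By (6),
$$Da=-(g+\partial_3\Phi)-(v+e_3)\cdot\nabla\psi,\qquad D|f|\le|\nabla\psi||\nabla_vh|.$$
Apply (5) to $a|f|$ and discard the nonnegative outflow:
$$\frac d{dt}\int a|f|\le-g_*M-\int|f|\,(v+e_3)\cdot\nabla\psi+\int a|\nabla_vh||\nabla\psi| .$$
Now write $|f|=f+2f_-$. The contribution of $f$ is given by (7). Since $F\ge0$, we have $f_-\le h$, however large $F$ is. Therefore
$$\frac{d\mathcal H}{dt}\le-g_*M+\int\big(2h|v+e_3|+a|\nabla_vh|\big)|\nabla\psi|\le-(g_*-\kappa)M .$$
The last step uses $|\nabla\psi(x)|\le\int|k(x,y)||\varrho(y)|\,dy$. ∎

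If $\kappa<g_*$ and $F_0\in\mathcal G(A,\beta)$, it follows that on any interval of existence $[0,T]$,
$$|f|\le C,\qquad\int(1+|v|^2)|f(t)|\le C,\qquad\int_0^TM\,dt\le C.\tag{8}$$

## 4. Pointwise bounds, uniformly in time

The bounds (8) do not exclude a small population of particles that is accelerated forever. We exclude it here.

We estimate the force along a trajectory, as in Pfaffelmoser [12] and Schaeffer [13], and use its time integral as the unknown, as in Pallard [11]. In a periodic domain, fast particles can meet many times; see Batt–Rein [2]. In our domain, repeated encounters require a small relative *vertical* velocity, which confines the particles to a thin region of phase space. This reduces the dependence on the maximal speed to a logarithm.

**Proposition 8.** *If $\kappa<g_*$ and $F_0\in\mathcal G(A,\beta)$, the solution is global and $F(t)\in\mathcal G(A_1,\beta_1)$ for all $t\ge0$. The constants $A_1,\beta_1$ depend only on $g,h,A,\beta$.*

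*Proof.* Fix a compact interval of existence $[0,T]$. Let
$$Q(\Delta)=\sup\int_J|\nabla\psi(t,Y(t))|\,dt .$$
The supremum is over intervals $J\subset[0,T]$ with $|J|\le\Delta$ and characteristics $Y$ that lie in $\Omega$ during $J$. The numbers
$$\Lambda=2+\sup_{\Delta\ge0}\Big(Q(\Delta)-\frac{g_*\Delta}2\Big),\qquad B=2+\sup_{\Delta>0}\frac{Q(\Delta)}{\Delta^{1/2}+\Delta}$$
are finite. Lemma 6 gives
$$F\le C\exp\big(-c\,(w/C_0-\Lambda)_+^2\big).\tag{9}$$
By (9) and Lemma 5, it suffices to bound $\Lambda$ independently of $T$.

Put $P=2C_0\Lambda$ and $L=\log P\ge1$. We claim that for all $\Delta>0$ and $R\ge1$,
$$Q(\Delta)\lesssim R^2\min(\Delta,\Delta^{2/3})+L^4\Big[\Delta^{1/2}+\Delta^{4/5}+\Delta\big(p^{1/2}+p^{1/5}\big)\Big],\qquad p=\frac{B^2}{R^2}+\frac BR.\tag{10}$$
Fix $J$ and $Y$, and write $u=v-\dot Y(t)$. By (4), we must estimate
$$\int_J\int\big(1+|x-Y(t)|^{-2}\big)|f| .$$

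**Step 1: the easy regions.** The region $|x-Y|\ge1/4$ contributes at most $CM(t)$ at time $t$.

By (8) and (9), the integral of $|f|$ in $v$ over
$$\{|v|<2R\}\cup\{|v|>P\}\cup\{|u_3|<P^{-2}\}$$
is at most $CR^3$. By Lemma 4(a), this region contributes at most $CR^2M(t)^{1/3}$. By (8) and Hölder's inequality, $\int_JM^{1/3}\lesssim\min(\Delta,\Delta^{2/3})$. These two regions are therefore covered by the first term of (10).

If $2R>P$, nothing remains. Otherwise the region $\{|v|\le P,\ |x-Y|<P^{-4}\}$ contributes at most $C\Delta/P\le C\Delta p^{1/2}$.

What remains is covered by $O(L^4)$ cells
$$V\le|v|<2V,\quad W\le\min(|u|,V)<2W,\quad\eta\le\min(|u_3|,V)<2\eta,\quad r\le|x-Y|<2r .$$
Here $V,W,\eta,r$ are integer powers of two with
$$R\le V\le P,\qquad P^{-2}/2\le\eta\le W\le V,\qquad P^{-4}/2\le r\le1/8 .$$
Fix a cell, and let $I$ be the integral of $|f|$ over it in $(t,x,v)$. The cell contributes at most $CI/r^2$. At each time its velocities have volume $O(\eta W^2)$, so
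$$I\lesssim I_0:=\Delta r^3\eta W^2.\tag{11}$$

**Step 2: the mass carried by fast characteristics.** In time $\ell$, the velocity of any characteristic in $\Omega$ has total variation at most $Q(\ell)+C\ell\lesssim B(\ell^{1/2}+\ell)$. We can thus divide $J$ into
$$N\lesssim1+\Delta\Big(\frac{B^2}{V^2}+\frac BV\Big)\le1+\Delta p\tag{12}$$
intervals $J'$ on each of which this variation is at most $V/4$.

Fix $J'$. Let $\mathcal S$ be the set of characteristics that meet the cell during $J'$. They have speed at least $V/2$ throughout their stay in $\Omega$ during $J'$. Let $b(\zeta)$ be the supremum of $|f|$ along that stay. By (6), Liouville's theorem and (8),
$$\int_{\mathcal S}b\,d\zeta\le\int_{|v|\ge V/2}|f(\inf J')|+\int_{J'}\int_{|v|\ge V/2}|\nabla\psi||\nabla_vh|\lesssim\frac1{V^2}\Big(1+\int_0^TM\Big)\lesssim\frac1{V^2}.\tag{13}$$

**Step 3: the time spent in the cell.** Take $X\in\mathcal S$. During its stay in $J'$, the relative velocity $u=\dot X-\dot Y$ has total variation at most $V/2$. We use the following observation.

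> If $|u-u_0|\le W/4$ on an interval of length $\ell$, where $|u_0|\ge W$, then $|X-Y|<2r$ for a total time $O(r/W+r\ell)$ in that interval.

Indeed, some component has $\sigma=|u_{0,i}|\ge W/\sqrt3$. The lift of $X_i-Y_i$ to $\mathbb R$ is monotone, with speed between $\sigma/2$ and $2\sigma$. It comes within $2r$ of $O(1+\sigma\ell)$ integers, and it spends time $O(r/\sigma)$ near each.

We apply this in two ways.

First, cut the stay into $O(V/W)$ pieces on which $u$ varies by at most $W/4$. The observation applies to each piece that meets the cell. The time in the cell is therefore
$$\lesssim\frac{Vr}{W^2}+r|J'| .$$

Second, cut the stay into $O(V/\eta)$ pieces on which $u$ varies by at most $\eta/4$. On a piece that meets the cell, $u_3$ has constant sign and $|u_3|\ge\eta/2$. Because the vertical direction is not periodic, the times with $|X_3-Y_3|<2r$ form a single interval, of length $O(r/\eta)$. Apply the observation on that interval. The time in the cell is therefore
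$$\lesssim\frac V\eta\Big(\frac rW+\frac{r^2}\eta\Big).$$

Since $\eta\le W$, the two estimates together bound this time by a constant times
$$\frac{Vr}{\eta W}+\min\Big(\frac{Vr^2}{\eta^2},\ r|J'|\Big).$$
Multiply by (13) and sum over the intervals $J'$. This gives
$$I\lesssim I_1+\min(I_2,I_3),\qquad I_1=\frac{Nr}{V\eta W},\quad I_2=\frac{Nr^2}{V\eta^2},\quad I_3=\frac{r\Delta}{V^2}.$$

**Step 4: interpolation.** Combining this with (11),
$$I\lesssim\min(I_0,I_1)+\min(I_0,I_2,I_3)\le(I_0I_1)^{1/2}+(I_0^2I_2I_3^2)^{1/5}.$$
The two products are
$$I_0I_1=r^4\Delta N\,\frac WV,\qquad I_0^2I_2I_3^2=r^{10}\Delta^4N\,\frac{W^4}{V^5}.$$
Since $W\le V$ and $V\ge1$, we obtain
$$I/r^2\lesssim(\Delta N)^{1/2}+(\Delta^4N)^{1/5}.$$
Using (12) and summing over the cells proves (10).

**Step 5: closing the estimate.** Take $R=B^{1/3}$ in (10). Then $p\lesssim B^{4/3}$, so $Q(\Delta)\lesssim L^4B^{2/3}(\Delta^{1/2}+\Delta)$ for all $\Delta$. Hence $B\lesssim L^{12}$.

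Next, for $\Delta\ge1$ take $R=\Delta^{1/7}$. Then $p\le2B^2\Delta^{-1/7}$, and (10) gives $Q(\Delta)\lesssim L^4B\Delta^{34/35}$. Since $Q$ is nondecreasing, Young's inequality yields, for all $\Delta$,
$$Q(\Delta)\le CL^{16}(1+\Delta)^{34/35}\le\frac{g_*\Delta}2+C'L^{560}.$$
Thus $\Lambda\le2+C'\log^{560}(2C_0\Lambda)$, which bounds $\Lambda$ independently of $T$. ∎

## 5. From spectral stability to exponential decay

Let $h$ be any regular steady state. Let $Z_h=(X_h,\dot X_h)$ be its flow, $D_0$ the derivative along that flow, and $t_b(x,v)$ the backward exit time. On $\mathcal X=C_b(\overline\Omega;\mathbb C^3)$ define
$$(\mathcal K(\tau)\mathbf e)(x)=\int k\big(x,X_h(\tau;y,v)\big)\;\mathbf e(y)\cdot\nabla_vh(y,v)\,dy\,dv .$$

By Lemma 6 with $\Lambda=0$, the density obtained by transporting $|\nabla_vh|$ for time $\tau$ is at most $Ce^{-c(\tau^2+w^2)}$ in $\Omega\times\mathbb R^3$. This has three consequences.

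- $\|\mathcal K(\tau)\|\le Ce^{-c\tau^2}$, by Lemma 4(a).
- $\mathcal K(\tau)$ is compact. Indeed, the image of the unit ball is equicontinuous by Lemma 4(b), and decays uniformly as $x_3\to\infty$ by (4).
- $\mathcal K$ is norm-continuous in $\tau$, by the last argument in the proof of Lemma 5.

Let $\widehat{\mathcal K}(\nu)=\int_0^\infty e^{-\nu\tau}\mathcal K(\tau)\,d\tau$. We call $h$ *spectrally stable* if $1-\widehat{\mathcal K}(\nu)$ is injective whenever $\operatorname{Re}\nu\ge0$.

To check this condition, suppose $\mathbf e=\widehat{\mathcal K}(\nu)\mathbf e$ and put
$$f(x,v)=\int_0^{t_b}e^{-\nu\tau}(\mathbf e\cdot\nabla_vh)(Z_h(-\tau;x,v))\,d\tau .\tag{14}$$
Then $|f|\lesssim e^{-cw^2}$ by Lemma 6. Liouville's theorem gives $\mathbf e=\nabla\psi$ with $\psi=K\int f\,dv$, and
$$(\nu+D_0)f=\nabla\psi\cdot\nabla_vh,\qquad f|_{\gamma_-}=0.\tag{15}$$
So it suffices to show that $\nabla\psi=0$ for every such mode.

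**Proposition 9.** *The conclusion of Theorem 2 holds for every spectrally stable regular steady state.*

*Proof.* We use the operator-valued Paley–Wiener theorem [5], [6, Theorem 0.7]. It states that if $\mathcal K\in L^1(\mathbb R_+;\mathcal B(\mathcal X))$ and $1-\widehat{\mathcal K}(\nu)$ is invertible for $\operatorname{Re}\nu\ge0$, then there is $\mathcal R\in L^1(\mathbb R_+;\mathcal B(\mathcal X))$ such that $\mathbf e=\mathcal K*\mathbf e+S$ implies $\mathbf e=S+\mathcal R*S$.

In our case $\widehat{\mathcal K}(\nu)$ is compact and entire, and it tends to $0$ as $|\nu|\to\infty$ in $\operatorname{Re}\nu\ge-1$. By the Fredholm alternative and continuity, $1-\widehat{\mathcal K}(\nu)$ is invertible for $\operatorname{Re}\nu\ge-\lambda$, for some $\lambda=\lambda(g,h)>0$. Applying the theorem to $e^{\lambda\tau}\mathcal K(\tau)$ gives
$$\sup_{t\le T}e^{\lambda t}\|\mathbf e(t)\|_\infty\le C_1\sup_{t\le T}e^{\lambda t}\|(\mathbf e-\mathcal K*\mathbf e)(t)\|_\infty\tag{16}$$
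for continuous $\mathbf e$, with $C_1$ independent of $T$.

Suppose $\|\nabla\psi\|_\infty\le\varepsilon\le g_*/2$ on $[0,T]$. Lemma 6 then applies with $\Lambda=0$. Integrating (6) gives
$$\nabla\psi(t)=S_0(t)+\int_0^t\mathcal K_F(t,s)\nabla\psi(s)\,ds .$$
Here $\mathcal K_F(t,s)$ is defined like $\mathcal K(t-s)$, with the true flow from time $s$ to time $t$ in place of $X_h$. The term $S_0$ is the field of the transported datum $f_0=F_0-h$.

The transported datum is bounded by $Ce^{-c(t^2+w^2)}$ and has $L^1$ norm at most $\|f_0\|_1$. By Lemma 4(a),
$$\|S_0(t)\|_\infty\le C\|f_0\|_1^{1/3}e^{-ct^2}.$$

We also have $\|\mathcal K_F(t,s)\|\le Ce^{-c(t-s)^2}$. The steady field is log-Lipschitz and differs from the true field by at most $\varepsilon$. By Osgood's lemma, the distance between the two flows tends to $0$ with $\varepsilon$, uniformly in the starting point and for bounded $t-s$. Lemma 4(c) and the Gaussian bounds on both kernels give
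$$\sup_{t\le T}\int_0^te^{\lambda(t-s)}\|\mathcal K_F(t,s)-\mathcal K(t-s)\|\,ds\le\frac1{2C_1}$$
for $\varepsilon=\varepsilon(g,h)$ small. Now (16) yields
$$\|\nabla\psi(t)\|_\infty\le C\|f_0\|_1^{1/3}e^{-\lambda t}\qquad(t\le T).\tag{17}$$

For small $\delta$ the right side is below $\varepsilon/2$, and so is $\|\nabla\psi(0)\|_\infty$. By continuity, (17) holds as long as the solution exists. Lemmas 5 and 6 then show that the solution is global.

Finally, by (6), (17) and Lemma 6, $f(t)$ differs from the transported datum by at most
$$C\|f_0\|_1^{1/3}\int_0^te^{-\lambda s}e^{-c((t-s)^2+w^2)}\,ds\lesssim\|f_0\|_1^{1/3}e^{-\lambda t}e^{-cw^2}.$$
Together with the two bounds on the transported datum, this gives (2) and the $L^1$ estimate. ∎

## 6. Proof of Theorem 1

First, $h$ is spectrally stable. If (15) holds with $\operatorname{Re}\nu\ge0$, then
$$D_0(a|f|)\le-g_*|f|+a|\nabla_vh||\nabla\psi| .$$
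Integration gives $g_*\|f\|_1\le\kappa\|f\|_1$, so $f=0$.

Now let $F_0\in\mathcal G(A,\beta)$. By Proposition 8 the solution is global and stays in $\mathcal G(A_1,\beta_1)$. Let $\delta$ be the constant of Proposition 9 for $(A_1,\beta_1)$. By (8), there is $t_0\le C/\delta$ with $M(t_0)\le\delta$. Proposition 9, applied from time $t_0$, gives (2) for $t\ge t_0$. Proposition 8 covers $t\le t_0$. ∎

## 7. Proof of Theorem 2

By Proposition 9, it suffices to exclude modes (14)–(15) with $\operatorname{Re}\nu\ge0$. Here $\nabla_vh=\mu'(E)v$, and $E$ is conserved by the steady flow. Integrating by parts in (14) gives
$$f=\mu'(E)\chi,\qquad\chi=\psi-\nu u,\qquad u(x,v)=\int_0^{t_b}e^{-\nu\tau}\psi(X_h(-\tau))\,d\tau,$$
and $(\nu+D_0)\chi=v\cdot\nabla\psi$.

Formula (5) for the steady flow, applied to $\psi\bar f$, gives $\int\bar f\,v\cdot\nabla\psi=\bar\nu\|\nabla\psi\|_2^2$. Applied to $|\mu'||\chi|^2$, it then gives the linearized energy–Casimir identity (compare [3]):
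$$\operatorname{Re}\nu\,\Big(\int|\mu'||\chi|^2+\|\nabla\psi\|_2^2\Big)+\frac12\int_{\gamma_+}|\mu'||\chi|^2|v_3|=0 .$$
If $\operatorname{Re}\nu>0$, this forces $\nabla\psi=0$. If $\nu=0$, then $\chi=\psi$ and $\|\nabla\psi\|_2^2=\int\mu'|\psi|^2\le0$.

It remains to treat $\nu\in i\mathbb R\setminus\{0\}$. In this case the identity shows that $u=0$ on $\gamma_+$.

*Nonzero horizontal frequencies.* Let $\psi_\xi(x_3)$ be a Fourier coefficient of $\psi$ in $x'$, with $\xi\ne0$. Fix an outgoing vertical velocity. The flight time $t_b$ and the height $z(\tau)=X_{h,3}(-\tau)$ do not depend on the horizontal velocity $v'$. Therefore
$$\int_0^{t_b}e^{-(\nu+i\xi\cdot v')\tau}\psi_\xi(z(\tau))\,d\tau=0\qquad\text{for all }v'\in\mathbb R^2 .$$
By injectivity of the Fourier transform, $\psi_\xi(z(\tau))=0$. Every height is reached by some trajectory, so $\psi_\xi=0$.

*The zero frequency.* Now $\psi$ and $f$ are independent of $x'$. Let $j=\int v_3f\,dv$. Integrating (15) in $v$ gives $j'=\nu\psi''$. Both $j$ and $\psi'$ vanish at infinity, so $j=\nu\psi'$. Since $\mu'(E)$ is even in $v_3$, this reads
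$$\psi'(x_3)=-\int v_3\,\mu'(E)\,u\,dv .$$
The function $u$ solves $(\nu+D_0)u=\psi$ and vanishes at both ends of each trajectory. Follow the trajectory through $(x,v)$ in a time direction in which its height decreases. Since $U'\ge g$, it reaches the wall within time $\sqrt{2x_3/g}$. Hence
$$|u|\le\sqrt{2x_3/g}\,\max_{[0,x_3]}|\psi|,\qquad\text{and so}\qquad|\psi'(x_3)|\le C\sqrt{x_3}\,\max_{[0,x_3]}|\psi| .$$
As $\psi(0)=0$, Gronwall's lemma gives $\psi=0$. ∎

## 8. Proof of Theorem 3

By uniqueness, $F$ is independent of $x'$. Write $z=x_3$. Then $0\le\partial_z\phi\le\|F\|_1$.

**Uniform bounds.** We use the relative entropy of [3]. Let
$$s=F\log(F/h)-F+h\ge(\sqrt F-\sqrt h)^2 .$$
We have $\theta Ds=-f\,v\cdot\nabla\psi$. By (5) and (7),
$$\theta\int s(t)+\frac12\|\nabla\psi(t)\|_2^2+\theta\int_0^t\!\!\int_{\gamma_+}s|v_3|\le C.\tag{18}$$
Thus $\|F\|_1\le C$, and the downward force lies between $g$ and $C$. The proof of Lemma 6, with $\Lambda=0$, shows that $w$ is comparable along each characteristic to its starting value $w_0$. The solution is therefore global and stays in a fixed class $\mathcal G(A_1,\beta_1)$.

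**From boundary dissipation to interior dissipation.** Put
$$m=he^{-\psi/\theta}=\mu(\tfrac12|v|^2+gz+\phi),\qquad r=F-m,\qquad q=\partial_t\phi .$$
Then $Dr=mq/\theta$, and $r=f$ on the wall. The continuity equation gives
$$q(t,z)=\int_0^zj(t,y)\,dy,\qquad j=\int v_3F\,dv=\int v_3r\,dv .$$
The weight $\varpi=(1+w_0^2)^2$ is constant on characteristics and comparable to $(1+w^2)^2$. Let $S(t,z)=\int\varpi v_3^2r^2\,dv$, so that $j^2\lesssim S$.

Apply (5) to $\varpi e^{-bz}v_3r^2$, where $b\ge1$. The terms at times $0$ and $T$ are bounded. The wall term is bounded by (18), because $f^2\le2(F+h)s$. Using $\partial_z\phi\ge0$, we get
$$\int_0^T\!\!\int\varpi e^{-bz}(bv_3^2+g)r^2\le C+C\int_0^T\!\!\int_0^\infty e^{-bz}|q|S^{1/2}\,dz\,dt,$$
with $C$ independent of $b$ and $T$. Young's convolution inequality gives
$$\|e^{-bz/2}q\|_{L^2_z}\le\frac2b\|e^{-bz/2}j\|_{L^2_z}.$$
The last term is therefore at most $Cb^{-1}\iint e^{-bz}S$, and it is absorbed on the left for $b$ large. We conclude that
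$$\int_0^\infty\!\!\int e^{-bz}r^2\le C .$$

**Conclusion.** Since $|r|\le Ce^{-cw^2}$, for each $\varepsilon>0$ there is a time $t_0\le C(\varepsilon)$ with $\|r(t_0)\|_1\le\varepsilon$. The potential $\psi$ is uniformly bounded, so at that time
$$\|\nabla\psi\|_2^2=\int\psi r+\int h\,\psi\,(e^{-\psi/\theta}-1)\le C\varepsilon .$$
As $|\psi|\le\sqrt z\,\|\nabla\psi\|_2$, we obtain $M(t_0)\le\varepsilon+C\sqrt\varepsilon$. Choose $\varepsilon$ small and apply Theorem 2 from time $t_0$. ∎

## 9. Theorem 1 fails for attractive interactions

Replace the Poisson equation by $\Delta\phi=\int F\,dv$, and take $G=0$. Then $h=0$ is a steady state with $\kappa=0$. We construct a second steady state.

Let $\Psi(z)$ solve
$$\Psi''=\int\big(-\Psi-\tfrac12|v|^2\big)_+\,dv=c_0(-\Psi)_+^{5/2},\qquad\Psi(z_0)=-d,\qquad\Psi'(z_0)=0 .$$
This function is convex and even about $z_0$. Where it is positive, its slope is $\pm(4c_0/7)^{1/2}d^{7/4}$. Choose $d>0$ so that this slope is $\pm g$, and then choose $z_0$ so large that $\Psi(0)>0$. Then
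$$F=\big(-\Psi(x_3)-\tfrac12|v|^2\big)_+,\qquad\phi=\Psi(x_3)-\Psi(0)-gx_3$$
is a nonzero, compactly supported steady state with zero inflow. So although Kim's local theorem holds for both signs, global attraction fails for the attractive one.
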